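\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.28in,top=.8in,right=1.28in,bottom=.8in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Descent of symbols]{Descent of symbols in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of characteristic $p>0$. We prove that a class in
$K_n^M(F)/p$ which becomes a symbol over a separable extension of $F$ is a
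symbol over $F$. This settles the descent question for symbols, considered by
Rost, for Milnor $K$-theory modulo the characteristic. We deduce that if
$[F:F^p]=p^d$, then every class in $K_d^M(F)/p$ is a symbol and every class in
$K_n^M(F)/p$ is a sum of at most $\binom dn$ symbols. Kato's method gives
these statements when $F$ is closed under extraction of $(p-1)^{\rm th}$
roots, which for odd $p$ excludes all function fields. As an application in
characteristic zero, we show that the top degree mod $p$ Galois cohomology of
a strictly henselian discretely valued field of mixed characteristic $(0,p)$
consists of symbols.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic different from $2$. By a theorem of Rost
(\cite{R}, Proposition 2), an element of the graded Witt ring of $F$ is
represented by a Pfister form as soon as this happens over an extension of odd
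degree. In the last section of that paper, Rost considers the corresponding
problem for symbols. For a prime $p$ and any field $F$, write
$k_n(F)=K_n^M(F)/p$, and call the classes $\{a_1,\dots,a_n\}$ with
$a_i\in F^*$ \emph{symbols}.

\begin{question}\label{question}
Let $L/F$ be a finite extension of degree prime to $p$. If
$\zeta\in k_n(F)$ becomes a symbol in $k_n(L)$, is $\zeta$ a symbol?
\end{question}

Suppose that $F$ contains a primitive $p^{\rm th}$ root of unity. By the
theorem of Merkurjev and Suslin (\cite{MS}), the case $n=2$ amounts to Albert's
problem on the cyclicity of division algebras of degree $p$ (cf.\ \cite{ABGV},
\S\S1--2). The answer is classical for $p=2,3$, and Belmans and Van den Bergh
(\cite{BV}) have recently obtained it for $p=5$.

Suppose now that $F$ has characteristic $p$. The theorem of Bloch, Gabber and
Kato identifies $k_n(F)$ with a group of logarithmic differential forms. Kato
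(\cite{K2} for $p=2$; \cite{K1}, \S1, and \cite{BK}, \S2, in general) found a
procedure for extracting symbols from such a form, and for $p=2$ it answers
(\ref{question}). For odd $p$ the procedure extracts a $(p-1)^{\rm th}$ root
at each step. One therefore runs it over an extension of degree prime to $p$
and comes back to $F$ by the transfer (cf.\ \cite{CT} and \cite{GS}, Chapter 9).
The transfer of a symbol is only known to be a sum of symbols, so this gives
no answer to (\ref{question}). We prove the following, with no hypothesis on
$F$, $n$ or $p$.

\begin{theorem}\label{int-main}
Let $F$ be a field of characteristic $p>0$ and $L/F$ a separable extension,
not necessarily algebraic. If $\zeta\in k_n(F)$ becomes a symbol in $k_n(L)$,
then $\zeta$ is a symbol. In particular, {\rm(\ref{question})} has an
affirmative answer for every field of characteristic $p$.
\end{theorem}

More precisely, $\zeta$ is a symbol if and only if its differential form can
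be written as $g\,dx_1\wedge\dots\wedge dx_n$ (\ref{main}). In the top degree
this condition is automatic. We thus obtain the following
(\ref{top}, \ref{length}).

\begin{theorem}\label{int-length}
Let $F$ be a field of characteristic $p$ with $[F:F^p]=p^d$, $d\geq1$. Every
element of $k_d(F)$ is a symbol. For $n\geq1$, every element of $k_n(F)$ is a
sum of at most $\binom dn$ symbols.
\end{theorem}

This applies to the function field of any $d$-dimensional variety over a
perfect field. Chapman and McKinnie (\cite{CM}, \S3) proved the bound
$\binom dn$ for the Kato--Milne groups $H^{n+1}_{p^m}(F)$. There the
multiplicative slots can be taken from a fixed $p$-basis, whereas in $k_n(F)$
a fixed $p$-basis generates only a finite subgroup. We also show that any
$r<d$ classes in $k_d(F)$ have $d-r$ common slots (\ref{linkage}), and that
every exact $d$-form on $F$ can be written as $dy_1\wedge\dots\wedge dy_d$
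(\ref{exact}). The results on logarithmic and on exact forms together give a
theorem in characteristic zero (\ref{wild}).

\begin{theorem}\label{int-henselian}
Let $K$ be a henselian discretely valued field of characteristic $0$ whose
residue field $\kappa$ has characteristic $p$ and satisfies
$[\kappa:\kappa^p]=p^{n-1}$, $n\geq2$. Every class in
$H^n(K,\mu_p^{\otimes n})$ which is not split by the maximal unramified
extension of $K$ is a symbol. If $\kappa$ is separably closed, then every
class in $H^n(K,\mu_p^{\otimes n})$ is a symbol.
\end{theorem}

Apart from (\ref{int-henselian}), we prove nothing about (\ref{question}) in
characteristic different from $p$. The cyclicity of $p$-algebras of degree $p$
concerns $H^2_p(F)$ and not $k_2(F)$, and is also a separate problem.

The proof of (\ref{int-main}) runs as follows. Finding a slot of a class comes
down to a problem on a finite extension $E/k$ with $E^p\subset k$. Given a
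$k$-linear form $\varphi$ on $E$, one needs $b\in E\setminus k$ with
$$\varphi(b)=\varphi(b^2)=\dots=\varphi(b^{p-1})=0 .$$
Kato solves these equations for $[E:k]=p$, where one cannot avoid enlarging
$k$ (\ref{degree-p}). We solve them over $k$ itself when $[E:k]\geq p^2$.
First we show that every subfield $E_1$ of degree $p$ on which $\varphi$ is
non-zero has a partner $E_2$ such that $\varphi$ is a tensor product of linear
forms on $E_1\otimes_kE_2$. The field $E_2$ is found over a cyclic extension
of $k$, but it descends to $k$ even when its natural generator does not. This
step is in the spirit of Albert's work on $p$-algebras with a metacyclic
splitting field (\cite{A}). We then solve the equations one at a time. If $b$
satisfies the first $j-1$ of them and $E_1=k(b)$, then so does $by$ for every
$y\in E_2$. As $E_2^*/k^*$ is killed by $p$, the element $y^j$ can be
prescribed up to a scalar, and the $j^{\rm th}$ equation becomes linear.

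\section{Some preliminaries}

We collect here the facts on differential forms that we need; a general
reference is (\cite{GS}, Chapter 9). Until the end of \S5, all fields have
characteristic $p>0$, and $n\geq1$.

An extension $E/k$ is of \emph{height one} if $E^p\subset k$. A family
$x=(x_j)$ in $E$ is \emph{$p$-independent} over $k$ if the monomials $x^I$ with
exponents $0\leq I_j\leq p-1$ are linearly independent over $k$. This holds if
and only if the $dx_j$ are linearly independent in $\Omega^1_{E/k}$. The family
is a \emph{$p$-basis} if these monomials form a basis of $E$, and then the
$dx_j$ form a basis of $\Omega^1_{E/k}$. Every $p$-independent family extends
to a $p$-basis. We use the following notation.

\noindent
$\bullet$ $\dlog a=da/a$ for $a\in E^*$, and
$\dlog(a_1,\dots,a_n)=\dlog a_1\wedge\dots\wedge\dlog a_n$.

\noindent
$\bullet$ For a $p$-basis $x$ of $E/k$ and $h\in E$, the \emph{constant term}
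$[h]_x\in k$ is the coefficient of the monomial $1$ in $h$.

\noindent
$\bullet$ For a $p$-basis $(x,y)$ of $E/k$, the constant term $[h]_y$ is taken
over $k(x)$. Thus $[[h]_y]_x=[h]_{x,y}$.

\noindent
$\bullet$ For a totally ordered $p$-basis $x$ and a set of indices
$s=\{s_1<\dots<s_n\}$, we put $\omega_s=\dlog(x_{s_1},\dots,x_{s_n})$. These
forms are a basis of $\Omega^n_{E/k}$.

\begin{lemma}\label{constant}
Let $E/k$ be of height one with $p$-basis $x$. If
$\sum h_s\omega_s\in\Omega^n_{E/k}$ is exact, then $[h_s]_x=0$ for all $s$.
If $[E:k]=p^n$, then the converse holds.
\end{lemma}

\begin{proof}
Both assertions follow from the $k$-linearity of $d$ and the formula
$d(x^I\omega_t)=x^I\big(\sum_jI_j\dlog x_j\big)\wedge\omega_t$.
\end{proof}

For a field $F$, put $\Omega^n_F=\Omega^n_{F/F^p}$. A $p$-basis of $F$ means a
$p$-basis of $F/F^p$. Let $\nu(n)_F$ be the kernel of the additive map
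$$\wp:\Omega^n_F\to\Omega^n_F/d\Omega^{n-1}_F,\qquad
h\dlog(a_1,\dots,a_n)\mapsto(h^p-h)\dlog(a_1,\dots,a_n).$$

\begin{theorem}[Bloch--Gabber--Kato; \cite{BK}, Theorem 2.1]\label{bgk}
The assignment $\{a_1,\dots,a_n\}\mapsto\dlog(a_1,\dots,a_n)$ defines an
isomorphism $\dlog:k_n(F)\to\nu(n)_F$.
\end{theorem}

Let $L/F$ be a separable extension. By MacLane's criterion,
$F\otimes_{F^p}L^p\simeq FL^p$. Hence a $p$-basis of $F$ extends to one of
$L$, and $L\otimes_F\Omega^n_F\to\Omega^n_L$ is injective. We denote the image
of $\omega\in\Omega^n_F$ by $\omega_L$.

\begin{lemma}\label{log}
Let $x$ be a $p$-basis of $F$ and $\omega=\sum h_s\omega_s\in\Omega^n_F$.
Suppose that $\omega_L\in\nu(n)_L$ for some separable extension $L/F$. Then
$d\omega=0$ and $[h_s]_x=h_s^p$ for all $s$.
\end{lemma}

\begin{proof}
Extend $x$ to a $p$-basis of $L$. This does not change the constant term of
an element of $F$. The form $\sum(h_s^p-h_s)\omega_s$ is exact over $L$, and
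$\sum h_s^p\omega_s$ is closed. Hence $d\omega=0$, and
$h_s^p-[h_s]_x=0$ by (\ref{constant}).
\end{proof}

The next lemma goes back to Jacobson (\cite{J}). We give the short proof.

\begin{lemma}\label{jacobson}
Let $E=k(x)$ be purely inseparable of degree $p$ over $k$, and $\delta$ the
$k$-derivation of $E$ with $\delta(x)=x$. An element $h\in E$ equals
$\delta(f)/f$ for some $f\in E^*$ if and only if $[h]_x=h^p$.
\end{lemma}

\begin{proof}
We have $\delta^p=\delta$ and $\delta^{p-1}(h)=h-[h]_x$. Let $T$ be the
$k$-linear operator $\delta-h$ on $E$. Jacobson's formula gives
$$T^p=\delta^p-h^p-\delta^{p-1}(h)=T+([h]_x-h^p).$$
If $T(f)=0$ with $f\neq0$, it follows that $[h]_x=h^p$. Conversely, if
$[h]_x=h^p$, then $T^p=T$. So $T(g)=jg$ for some $g\neq0$ and some integer
$j$, and $T(x^{-j}g)=0$.
\end{proof}

\section{Linear forms on inseparable extensions}

Throughout this section:

\noindent
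$\bullet$ $E/k$ is a finite extension of height one.

\noindent
$\bullet$ All subfields of $E$ are understood to contain $k$.

\noindent
$\bullet$ $\varphi:E\to k$ is a $k$-linear map.

\begin{lemma}\label{projection}
Let $E_1$ be a subfield of $E$ with $\varphi(E_1)\neq0$. There is an
$E_1$-linear map $\psi:E\to E_1$ with $\psi(1)=1$ and
$\varphi\circ\psi=\varphi$.
\end{lemma}

\begin{proof}
The radical of the pairing $(u,v)\mapsto\varphi(uv)$ on $E_1$ is a proper
ideal, hence zero. So for $y\in E$ there is a unique $\psi(y)\in E_1$ with
$\varphi(u\psi(y))=\varphi(uy)$ for all $u\in E_1$. Uniqueness shows that
$\psi$ is $E_1$-linear and that $\psi(1)=1$. Taking $u=1$ gives
$\varphi\circ\psi=\varphi$.
\end{proof}

\begin{lemma}\label{partner}
Let $E_1$ be a subfield with $[E:E_1]=p$, and $\psi:E\to E_1$ an $E_1$-linear
map with $\psi(1)=1$. There is a subfield $E_2$ of $E$ with $[E_2:k]=p$,
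$E_1\cap E_2=k$ and $\psi(E_2)=k$.
\end{lemma}

\begin{proof}
Write $E=E_1(x)$ and let $\delta$ be the $E_1$-derivation with $\delta(x)=x$.
Constant terms are taken over $E_1$. The pairing $(u,v)\mapsto[uv]_x$ is
non-degenerate, so there is $h\in E$ with $\psi(u)=[hu]_x$ for all $u$. We
have $[h]_x=1$ and $h^p\in k^*$.

Let $k'=k(\mu)$, where $\mu^{p-1}=h^{-p}$. Then $k'/k$ is cyclic, say with
group $\Gamma$, and $\chi(\sigma)=\sigma(\mu)/\mu$ defines an injective
character $\chi:\Gamma\to\F_p^*$. As $k'/k$ is separable, $E'=E\otimes_kk'$
and $E_1'=E_1\otimes_kk'$ are fields of height one over $k'$, and $x$ is a
$p$-basis of $E'/E_1'$. Extend $\delta$ and $\psi$ to $E'$ by $k'$-linearity.
We have
$$(\mu h)^p=\mu=[\mu h]_x .$$
By (\ref{jacobson}), there is $f\in E'^*$ with $\delta(f)/f=\mu h$.

The group $E'^*/k'^*$ is killed by $p$, and $g\mapsto\delta(g)/g$ is a
homomorphism of $\F_p[\Gamma]$-modules $E'^*/k'^*\to E'$. The idempotent
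$|\Gamma|^{-1}\sum_\sigma\chi(\sigma)^{-1}\sigma$ fixes $\mu h$. Applying it
to the class of $f$, we may assume in addition that
$$\sigma(f)\in f^{\chi(\sigma)}k'^*\quad\text{for all }\sigma\in\Gamma .$$
Then $k'(f)$ is stable under $\Gamma$. Since $\delta(f)\neq0$, it has degree
$p$ over $k'$ and is not contained in $E_1'$. By Galois descent,
$k'(f)=E_2\otimes_kk'$ for a subfield $E_2$ of $E$ of degree $p$, and
$E_1\cap E_2=k$. For $1\leq i\leq p-1$ we have
$$\psi(f^i)=[hf^i]_x=(i\mu)^{-1}[\delta(f^i)]_x=0 .$$
Therefore $\psi(k'(f))=k'$, and $\psi(E_2)\subset k'\cap E_1=k$. Equality
holds because $\psi(1)=1$.
\end{proof}

\begin{theorem}\label{powers}
Suppose that $[E:k]\geq p^2$. Then there exists $b\in E\setminus k$ with
$\varphi(b^i)=0$ for $1\leq i\leq p-1$.
\end{theorem}

\begin{proof}
Passing to a subfield, we assume that $[E:k]=p^2$. We may also assume that
$\varphi\neq0$.

\vskip 2mm
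\noindent
{\it Case 1: $\varphi(1)=0$.}
Choose $x\in E$ with $\varphi(x)\neq0$. Then $E_1=k(x)$ has degree $p$. Let
$\psi$ and $E_2$ be given by (\ref{projection}) and (\ref{partner}). We have
$\varphi(E_2)=\varphi(\psi(E_2))=\varphi(k)=0$, so any $b\in E_2\setminus k$
will do.

\vskip 2mm
\noindent
{\it Case 2: $\varphi(1)\neq0$.}
We show by induction on $j$, for $0\leq j\leq p-1$, that some
$b\in E\setminus k$ satisfies $\varphi(b^i)=0$ for $1\leq i\leq j$. For $j=0$
there is no condition. Let $j\geq1$ and let $b$ satisfy the conditions for
$j-1$. Put $E_1=k(b)$. Since $\varphi(1)\neq0$, we have $\psi$ and $E_2$ as in
(\ref{projection}) and (\ref{partner}). For $y\in E_2$ and $i\geq1$, the
element $\psi(y^i)$ lies in $k$, so that
\begin{equation}\label{product}
\varphi((by)^i)=\varphi(b^i\psi(y^i))=\varphi(b^i)\,\psi(y^i).
\end{equation}
As $\dim_kE_2=p\geq2$, there is $z\in E_2^*$ with $\psi(z)=0$. Note that
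$z\notin k$. Choose $r$ with $rj\equiv1\pmod p$ and put $y=z^r$. Since
$z^p\in k^*$, we have $y^j\in zk^*$. Hence $\psi(y^j)=0$ and $y\notin k$.
Then $y\notin E_1$, and so $by\notin k$. The first factor on the right of
(\ref{product}) vanishes for $1\leq i<j$, and the second vanishes for $i=j$.
Thus $by$ satisfies the conditions for $j$.
\end{proof}

\begin{remark}\label{degree-p}
The theorem fails for $[E:k]=p$. Let $k=\F_3(t)$ and $E=k(x)$ with $x^3=t$,
and put $\varphi(1)=\varphi(x^2)=1$, $\varphi(x)=0$. The kernel of $\varphi$
consists of the elements $b=ux+v(x^2-1)$ with $u,v\in k$, and
$\varphi(b^2)=u^2+2tuv-v^2$. This form is anisotropic because $t^2+1$ is not
a square in $k$.
\end{remark}

\section{A descent theorem}

Let $E/k$ be of height one and degree $p^n$, and let
$\omega\in\Omega^n_{E/k}$. A sequence $a=(a_1,\dots,a_m)$ in $E$ is said to be
\emph{adapted} to $\omega$ if it is $p$-independent over $k$ and $a^I\omega$ is
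exact for every non-zero $I\in\{0,\dots,p-1\}^m$. The empty sequence is
adapted to every form.

\begin{lemma}\label{extend}
Every sequence of length $m\leq n-1$ adapted to $\omega$ extends to an adapted
sequence of length $n-1$.
\end{lemma}

\begin{proof}
It suffices to add one term to an adapted sequence $a$ of length $m\leq n-2$.
Choose a $p$-basis $(a,x)$ of $E/k$ and write $\omega=h\dlog(a,x)$. The map
$u\mapsto[uh]_x$ is a $k(a)$-linear form on $E$, and $[E:k(a)]\geq p^2$. By
(\ref{powers}), there is $b\in E\setminus k(a)$ with $[b^ih]_x=0$ for
$1\leq i\leq p-1$. For these $i$ and for every $I$, we get
$$[a^Ib^ih]_{a,x}=\big[a^I[b^ih]_x\big]_a=0 .$$
So $a^Ib^i\omega$ is exact, by (\ref{constant}). For $i=0$ and $I\neq0$ it is
exact by hypothesis. Hence $(a,b)$ is adapted to $\omega$.
\end{proof}

\begin{lemma}\label{normal}
Let $a=(a_1,\dots,a_{n-1})$ be adapted to $\omega$, and let $(a,x)$ be a
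$p$-basis of $E/k$. Write $\omega=h\dlog(a,x)$. Then $[h]_x=[h]_{a,x}$.
\end{lemma}

\begin{proof}
Write $[h]_x=\sum c_Ja^J$ with $c_J\in k$. For $J\neq0$, choose
$I\in\{0,\dots,p-1\}^{n-1}$ with $I\equiv-J\pmod p$. Then $a^{I+J}\in k^*$,
and $c_Ja^{I+J}=[a^Ih]_{a,x}=0$ by (\ref{constant}). Hence $[h]_x=c_0$.
\end{proof}

\begin{prop}\label{exact}
Let $E/k$ be of height one and degree $p^n$, and let $\omega\in\Omega^n_{E/k}$
be exact. Then there are $a_1,\dots,a_{n-1}\in E^*$ and $c\in E$ such that
$$\omega=\dlog(a_1,\dots,a_{n-1})\wedge dc
=da_1\wedge\dots\wedge da_{n-1}\wedge d\Big(\frac{c}{a_1\cdots a_{n-1}}\Big).$$
\end{prop}

\begin{proof}
By (\ref{extend}), there are $a$, $x$ and $h$ as in (\ref{normal}). We have
$[h]_x=[h]_{a,x}=0$, so $h=\sum_{i=1}^{p-1}h_ix^i$ with $h_i\in k(a)$. Take
$c=\sum h_ix^i/i$.
\end{proof}

\begin{theorem}\label{main}
Let $L/F$ be a separable extension, and let $\omega\in\Omega^n_F$ be a non-zero
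form with $\omega_L\in\nu(n)_L$. The following are equivalent.

\noindent
i) $\omega=\dlog(a_1,\dots,a_n)$ for some $a_i\in F^*$.

\noindent
ii) $\omega_L=\dlog(b_1,\dots,b_n)$ for some $b_i\in L^*$.

\noindent
iii) $\omega=g\,dx_1\wedge\dots\wedge dx_n$ for some $g,x_1,\dots,x_n\in F$.

\noindent
If iii) holds and $E=F^p(x_1,\dots,x_n)$, then $\omega$ comes from
$\Omega^n_{E/F^p}$, and any sequence of length less than $n$ in $E$ which is
adapted to $\omega$ can be taken as the beginning of $a_1,\dots,a_n$.
\end{theorem}

\begin{proof}
It is clear that i) implies ii).

\vskip 2mm
\noindent
{\it Step 1: ii) implies iii).}
The set $E=\{u\in F\mid du\wedge\omega=0\}$ is a subfield of $F$ containing
$F^p$. Since $\omega_L\neq0$, the $b_i$ are $p$-independent in $L$, and
$$\{u\in L\mid du\wedge\omega_L=0\}=L^p(b_1,\dots,b_n).$$
The span of the $db_i$ is the smallest subspace $W$ of $\Omega^1_L$ with
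$\omega_L\in\bigwedge^nW$. It is therefore contained in
$L\otimes_F\Omega^1_F$. So $db_i$ vanishes in $\Omega^1_{L/FL^p}$, that is,
$b_i\in FL^p$.

Identify $FL^p$ with $F\otimes_{F^p}L^p$. On this field, the map
$u\mapsto du\wedge\omega_L$ is the scalar extension of the $F^p$-linear map
$F\to\Omega^{n+1}_F$, $u\mapsto du\wedge\omega$, followed by the injection
$$\Omega^{n+1}_F\otimes_{F^p}L^p=\Omega^{n+1}_F\otimes_FFL^p
\hookrightarrow\Omega^{n+1}_L .$$
Comparing kernels gives $E\otimes_{F^p}L^p=L^p(b_1,\dots,b_n)$, so
$[E:F^p]=p^n$. Let $x_1,\dots,x_n$ be a $p$-basis of $E/F^p$. The $dx_i$ are
linearly independent in $\Omega^1_F$, and $dx_i\wedge\omega=0$ for all $i$.
This gives iii).

\vskip 2mm
\noindent
{\it Step 2: iii) implies i) and the last assertion.}
Put $k=F^p$ and $E=k(x_1,\dots,x_n)$. Since $\omega\neq0$, we have
$[E:k]=p^n$, and $\Omega^n_{E/k}\to\Omega^n_F$ is injective. By (\ref{log}),
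$dg\wedge dx_1\wedge\dots\wedge dx_n=0$. Hence $g\in E$ and
$\omega\in\Omega^n_{E/k}$.

By (\ref{extend}), the given adapted sequence, which may be empty, extends to
an adapted sequence $a=(a_1,\dots,a_{n-1})$. Choose $x$ with $E=k(a,x)$, and
write $\omega=h\dlog(a,x)$ with $h\in E$. Apply (\ref{log}) to a $p$-basis of
$F$ extending $(a,x)$. Together with (\ref{normal}), this gives
$$[h]_x=[h]_{a,x}=h^p .$$
By (\ref{jacobson}) for the extension $E/k(a)$, there is $a_n\in E^*$ with
$\dlog a_n\equiv h\dlog x$ modulo the span of $da_1,\dots,da_{n-1}$. Thus
$\omega=\dlog(a_1,\dots,a_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int-main}]
The zero class is a symbol, so let $\zeta\neq0$. By (\ref{bgk}),
$\omega=\dlog\zeta$ is non-zero, and it satisfies ii) of (\ref{main}). Hence
$\omega=\dlog(a_1,\dots,a_n)$ with $a_i\in F^*$, and
$\zeta=\{a_1,\dots,a_n\}$ by (\ref{bgk}).
\end{proof}

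\begin{cor}\label{top}
If $[F:F^p]=p^n$, then every element of $k_n(F)$ is a symbol.
\end{cor}

\begin{proof}
Every element of $\Omega^n_F$ has the shape iii) of (\ref{main}). Apply
(\ref{main}) with $L=F$, and then (\ref{bgk}).
\end{proof}

\begin{cor}\label{linkage}
Let $[F:F^p]=p^n$ and $\zeta_1,\dots,\zeta_r\in k_n(F)$, where $1\leq r<n$.
Then there are $a_i,b_{ji}\in F^*$ such that
$$\zeta_j=\{a_1,\dots,a_{n-r},b_{j1},\dots,b_{jr}\}\quad
\text{for }1\leq j\leq r .$$
\end{cor}

\begin{proof}
Put $\omega_j=\dlog\zeta_j$. We may assume that $\omega_1\neq0$, and we write
$\omega_j=g_j\omega_1$. Choose a subfield $E_1$ of degree $p^{r-1}$ over $F^p$
containing $g_2,\dots,g_r$, and a $p$-basis $z$ of $E_1/F^p$. The map
$\eta\mapsto\dlog(z)\wedge\eta$ is an isomorphism
$\Omega^{n-r+1}_{F/E_1}\to\Omega^n_F$ which takes exact forms to exact forms.
Let $\eta$ correspond to $\omega_1$. By (\ref{extend}) for $F/E_1$, there is a
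sequence $a$ of length $n-r$ adapted to $\eta$. Since $g_j\in E_1$, the forms
$g_ja^I\eta$ with $I\neq0$ are exact over $E_1$. Hence $a$ is adapted to every
$\omega_j$. For $\zeta_j\neq0$ we apply the last assertion of (\ref{main}), and
for $\zeta_j=0$ we take all $b_{ji}=1$.
\end{proof}

\begin{example}
Let $X$ be a smooth projective variety of dimension $n$ with trivial canonical
bundle over an algebraically closed field of characteristic $p$. After
scaling, a generator $\omega$ of $H^0(X,\Omega^n)$ is either fixed or killed by
the Cartier operator. At the generic point it is then logarithmic or exact. By
(\ref{top}) and (\ref{exact}), $\omega$ is the pull-back of the standard
invariant volume form of $\mathbb G_m^n$ or of $\mathbb G_a^n$ under a
generically \'etale rational map.
\end{example}

\section{The symbol length of a field of finite $p$-rank}

In this section we show that the inductive step of Kato's procedure can be
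carried out without leaving the ground field. We use the following notation.

\noindent
$\bullet$ $F$ is a field with a finite $p$-basis $x=(x_1,\dots,x_d)$.

\noindent
$\bullet$ $L$ is the closure of $F$ under extraction of $(p-1)^{\rm th}$ roots
in a separable closure. It is Galois over $F$, its finite subextensions have
degree prime to $p$, and $x$ is a $p$-basis of $L$.

\noindent
$\bullet$ $L_j=L^p(x_1,\dots,x_j)$ for $0\leq j\leq d$, and
$\delta_j=x_j\,\partial/\partial x_j$.

\noindent
$\bullet$ For $h\in L_j$, the constant term $[h]_{x_j}$ is taken over
$L_{j-1}$.

\noindent
$\bullet$ The sets $s=\{s_1<\dots<s_n\}$ are ordered lexicographically. The
\emph{leading term} of a non-zero form $\sum h_t\omega_t$ is $h_s\omega_s$,
where $s$ is the largest index with $h_s\neq0$.

Replacing an element of $s$ by a larger integer not in $s$ makes $s$ larger.
It follows that if $y_i\in L_{s_i}^*$ and the elements
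$u_i=\delta_{s_i}(y_i)/y_i$ are non-zero, then $\dlog(y_1,\dots,y_n)$ has
leading term $u_1\cdots u_n\,\omega_s$.

The following lemma is Kato's (\cite{K1}, \S1; cf.\ \cite{BK}, \S2, and
\cite{CT}). We include a proof, since we need to know in which fields the
slots lie.

\begin{lemma}\label{kato}
Let $\omega\in\nu(n)_L$ be non-zero, with leading term $h\omega_s$. Then there
are $y_i\in L_{s_i}^*$ with $h=\prod_{i=1}^n\delta_{s_i}(y_i)/y_i$.
\end{lemma}

\begin{proof}
Suppose that we replace $x_{s_m}$ by an element
$y\in L_{s_m}\setminus L_{s_m-1}$. The fields $L_j$ and the index $s$ do not
change, nor does the restriction of $\delta_j$ to $L_j$ for $j\neq s_m$. The
leading coefficient is divided by $\delta_{s_m}(y)/y$. We make such
replacements for $m=n,\dots,1$ in turn, and at each stage we write
$\omega=\sum h_t\omega_t$ in the current $p$-basis. Put $s_0=0$ and
$s_{n+1}=d+1$.

Let $0\leq m\leq n$, and suppose that $h_s\in L_{s_{m+1}-1}$. For $m=n$ this
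holds at the outset. We claim that $h_s\in L_{s_m}$. Let $s_m<j<s_{m+1}$. The
form $\omega$ is closed by (\ref{log}), and the coefficient of
$\omega_{s\cup\{j\}}$ in $d\omega$ gives
$$\delta_j(h_s)=\sum_{i=1}^n\pm\,
\delta_{s_i}\big(h_{s\cup\{j\}\setminus\{s_i\}}\big).$$
For $i\leq m$, the index $s\cup\{j\}\setminus\{s_i\}$ is larger than $s$, so
the $i^{\rm th}$ term is zero. For $i>m$, every monomial of the $i^{\rm th}$
term involves $x_{s_i}$, and no such monomial occurs on the left. Hence
$\delta_j(h_s)=0$, which proves the claim.

Suppose that $m\geq1$, and put $c=[h_s]_{x_{s_m}}\in L_{s_m-1}$. By
(\ref{log}), $[h_s]_x=h_s^p\neq0$, and so $c\neq0$. By the definition of $L$,
there is $\mu\in L^p$ with $\mu^{p-1}=(c/h_s)^p$. The element $u=\mu h_s/c$
satisfies $[u]_{x_{s_m}}=\mu=u^p$. By (\ref{jacobson}),
$u=\delta_{s_m}(y_m)/y_m$ for some $y_m\in L_{s_m}\setminus L_{s_m-1}$. After
we replace $x_{s_m}$ by $y_m$, the leading coefficient is
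$c/\mu\in L_{s_m-1}$. We may thus continue with $m-1$.

When $m=0$, the leading coefficient lies in $L^p$, and by (\ref{log}) it equals
its own $p^{\rm th}$ power. It therefore lies in $\F_p^*$, and we absorb it by
replacing $y_1$ with a power of $y_1$.
\end{proof}

\begin{prop}\label{leading}
Let $\omega\in\nu(n)_F$ be non-zero. There are $a_1,\dots,a_n\in F^*$ such that
$\dlog(a_1,\dots,a_n)$ has the same leading term as $\omega$.
\end{prop}

\begin{proof}
Let $h\omega_s$ be the leading term. Choose $y_i$ as in (\ref{kato}) and put
$u_i=\delta_{s_i}(y_i)/y_i\in L_{s_i}^*$, so that $h=u_1\cdots u_n$. The group
$\Gamma=\Gal(L/F)$ preserves each $L_j$ and commutes with each $\delta_j$.

Let $\sigma\in\Gamma$ and $c_i=\sigma(u_i)/u_i\in L_{s_i}^*$. Since $h\in F$,
we have $c_1\cdots c_n=1$. We show by descending induction that
$c_m\in\F_p^*$. If $c_i\in\F_p^*$ for $i>m$, then the product relation gives
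$c_m\in L_{s_m-1}$. Applying (\ref{jacobson}) to $\sigma(y_m)$ and to $y_m$, we
find
$$c_m^pu_m^p=[c_mu_m]_{x_{s_m}}=c_m[u_m]_{x_{s_m}}=c_mu_m^p .$$
Hence $c_m\in\F_p^*$. Thus $\Gamma$ acts on $u_i$ by a character
$\chi_i:\Gamma\to\F_p^*$, and $\chi_1\cdots\chi_n=1$.

The map $y\mapsto\delta_{s_i}(y)/y$ is a homomorphism of
$\F_p[\Gamma]$-modules $L_{s_i}^*/L^{*p}\to L$. On the submodule generated by
$y_i$, the group $\Gamma$ acts through a finite quotient of order prime to $p$.
We may therefore replace $y_i$ by its $\chi_i$-component without changing
$u_i$. Then $\sigma(\dlog y_i)=\chi_i(\sigma)\dlog y_i$ for all $\sigma$. So
$\dlog(y_1,\dots,y_n)$ is fixed by $\Gamma$, and equals $\eta_L$ for some
$\eta\in\Omega^n_F$. The leading term of $\eta$ is $h\omega_s$. By
(\ref{main}), $\eta=\dlog(a_1,\dots,a_n)$ with $a_i\in F^*$.
\end{proof}

\begin{theorem}\label{length}
If $[F:F^p]=p^d$, then every element of $k_n(F)$ is a sum of at most
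$\binom dn$ symbols.
\end{theorem}

\begin{proof}
Let $\zeta\in k_n(F)$ be non-zero. By (\ref{leading}), we can subtract a symbol
from $\zeta$ so that its differential form either vanishes or has a smaller
leading index. There are $\binom dn$ indices, and $\dlog$ is injective.
\end{proof}

\section{The top degree cohomology of henselian fields}

The notation for this section is as follows.

\noindent
$\bullet$ $K$ is a henselian discretely valued field of characteristic $0$,
with normalized valuation $v$, valuation ring $R$ and parameter $\pi$.

\noindent
$\bullet$ The residue field $\kappa$ has characteristic $p$, and
$[\kappa:\kappa^p]=p^d$. A bar denotes reduction modulo $\pi$.

\noindent
$\bullet$ $e'=pv(p)/(p-1)$, and $n\geq2$.

\noindent
$\bullet$ $U^0=k_n(K)$. For $m\geq1$, the subgroup $U^m$ is generated by the
symbols $\{1+\pi^mx,y_1,\dots,y_{n-1}\}$ with $x\in R$ and $y_i\in K^*$. We put
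$\gr^m=U^m/U^{m+1}$.

We recall the following results of Bloch and Kato (\cite{BK}, \S\S4--5; see
also \cite{K1}).

\begin{theorem}\label{filtration}
a) The Galois symbol $k_n(K)\to H^n(K,\mu_p^{\otimes n})$ is bijective.

\noindent
b) There is a surjective homomorphism $k_n(\kappa)\oplus k_{n-1}(\kappa)\to\gr^0$.
For units $y_i\in R^*$, it sends $\{\bar y_1,\dots,\bar y_n\}$ to
$\{y_1,\dots,y_n\}$, and $\{\bar y_1,\dots,\bar y_{n-1}\}$ to
$\{y_1,\dots,y_{n-1},\pi\}$.

\noindent
c) For $m\geq1$ there is a surjective homomorphism
$\rho_m:\Omega^{n-1}_\kappa\oplus\Omega^{n-2}_\kappa\to\gr^m$, given on the two
summands by
\begin{align*}
\bar x\dlog(\bar y_1,\dots,\bar y_{n-1})&\mapsto\{1+\pi^mx,y_1,\dots,y_{n-1}\},\\
\bar x\dlog(\bar y_1,\dots,\bar y_{n-2})&\mapsto\{1+\pi^mx,y_1,\dots,y_{n-2},\pi\}.
\end{align*}

\noindent
d) Let $1\leq m<e'$. If $p\nmid m$, then the restriction of $\rho_m$ to
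$\Omega^{n-1}_\kappa$ is surjective. If $p\mid m$, then $\rho_m$ vanishes on the
closed forms of both summands.

\noindent
e) $U^m=0$ for $m>e'$.
\end{theorem}

Let $V=\Omega^1_\kappa\oplus\kappa\epsilon$, a vector space of dimension $d+1$.
Define a homomorphism $\lambda:K^*\to V$ by
$\lambda(\pi^iu)=\dlog\bar u+i\epsilon$ for $u\in R^*$. We regard $\rho_m$ as a
map on
$\bigwedge^{n-1}V=\Omega^{n-1}_\kappa\oplus(\Omega^{n-2}_\kappa\wedge\epsilon)$.
By multilinearity and the relation $\{\pi,\pi\}=\{-1,\pi\}$, we have
\begin{equation}\label{rho}
\{1+\pi^mx,y_1,\dots,y_{n-1}\}
=\rho_m\big(\bar x\,\lambda(y_1)\wedge\dots\wedge\lambda(y_{n-1})\big)
\quad\text{in }\gr^m
\end{equation}
for all $x\in R$ and all $y_i\in K^*$.

Suppose that $n=d+1$. We call a symbol \emph{regular of level $m$} if it can be
written as $\{u,b_1,\dots,b_{n-1}\}$ in such a way that
$\lambda(b_0),\dots,\lambda(b_{n-1})$ is a basis of $V$, where

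\noindent
$\bullet$ $b_0=u$, if $m=0$;

\noindent
$\bullet$ $b_0=1-u$ and $v(b_0)=m$, if $m\geq1$.

\begin{lemma}\label{approximation}
Let $n=d+1$ and let $\tau$ be a regular symbol of level $m$. Then every element
of $\tau+U^{m+1}$ is a symbol.
\end{lemma}

\begin{proof}
By (\ref{filtration}, e), it suffices to prove the following for each $j>m$.
Given $\xi\in\gr^j$, there is a regular symbol $\tau'$ of level $m$ such that
$\tau'-\tau$ lies in $U^j$ and represents $\xi$.

For $0\leq i\leq n-1$, let $\theta_i$ be the exterior product of the
$\lambda(b_l)$ with $l\neq i$. The $\theta_i$ form a basis of
$\bigwedge^{n-1}V$, so $\xi=\sum\rho_j(\bar x_i\theta_i)$ with $x_i\in R$. We
produce these summands one after another, by modifications which change neither
the level nor any $\lambda(b_l)$.

For $i=0$, replace $u$ by $u(1+\pi^jx_0)$. By (\ref{rho}), this adds an element
of $U^j$ with class $\rho_j(\bar x_0\theta_0)$. Since $j>m$, the element $b_0$
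is multiplied by a unit congruent to $1$.

For $i\geq1$, replace $b_i$ by $b_i(1-c)$, where $v(c)\geq j-m$. This adds
$$\pm\{u,1-c,b_1,\dots,\widehat{b_i},\dots,b_{n-1}\}.$$
If $m=0$, this element lies in $U^j$ and has class
$\pm\rho_j(\overline{c/\pi^j}\,\theta_i)$. Suppose that $m\geq1$. We have
$1-b_0(1-c)=u(1+b_0c/u)$ and $\{u,b_0\}=0$. The Steinberg relation for
$b_0(1-c)$ therefore gives
$$\{u,1-c\}=-\{1+b_0c/u,\ b_0(1-c)\}.$$
By (\ref{rho}), the added element lies in $U^j$ and has class
$\pm\rho_j(\overline{b_0c/\pi^j}\,\theta_i)$. In both cases a suitable choice of
$c$ gives $\rho_j(\bar x_i\theta_i)$.
\end{proof}

\begin{theorem}\label{wild}
Let $n=d+1\geq2$. Every class in $H^n(K,\mu_p^{\otimes n})$ which is non-zero
over the maximal unramified extension $K^{ur}$ of $K$ is a symbol.
\end{theorem}

\begin{proof}
By (\ref{filtration}, a), we may work with the corresponding class
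$\zeta\in k_n(K)$. By Hensel's lemma, $1+x$ is a $p^{\rm th}$ power in $K^{ur}$
whenever $v(x)\geq e'$. Hence $\zeta\in U^m\setminus U^{m+1}$ for some $m$ with
$0\leq m<e'$. By (\ref{approximation}), it suffices to represent the class of
$\zeta$ in $\gr^m$ by a regular symbol of level $m$.

Suppose that $m=0$. Since $\Omega^n_\kappa=0$, we have $k_n(\kappa)=0$. So the
class comes from a non-zero element of $k_d(\kappa)$. By (\ref{top}), this
element is a symbol $\{\bar a_1,\dots,\bar a_d\}$ with $a_i\in R^*$. By
(\ref{bgk}), the $\dlog\bar a_i$ form a basis of $\Omega^1_\kappa$. Thus
$\{a_1,\dots,a_d,\pi\}$ represents the class and is regular of level $0$.

Suppose that $p\nmid m$. Let $a_1,\dots,a_d\in R^*$ lift a $p$-basis of
$\kappa$. By (\ref{filtration}, d), the class is represented by
$\{1+\pi^mx,a_1,\dots,a_d\}$ for some $x\in R^*$. This symbol is regular,
because $\lambda(-\pi^mx)=\dlog\bar x+m\epsilon$ does not lie in
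$\Omega^1_\kappa$.

Suppose finally that $m>0$ and $p\mid m$. All forms in
$\Omega^{n-1}_\kappa=\Omega^d_\kappa$ are closed. By (\ref{filtration}, d), the
class is $\rho_m(\eta\wedge\epsilon)$ for some $\eta\in\Omega^{d-1}_\kappa$ with
$d\eta\neq0$. By (\ref{exact}), there are $c,a_1,\dots,a_{d-1}\in R^*$ with
$$d\eta=d\bar c\wedge\dlog(\bar a_1,\dots,\bar a_{d-1}).$$
The form $\eta-\bar c\dlog(\bar a_1,\dots,\bar a_{d-1})$ is closed, so the class
is represented by
$$\{1+\pi^mc,a_1,\dots,a_{d-1},\pi\}.$$
Here $\lambda(-\pi^mc)=\dlog\bar c$. Since $d\eta\neq0$, the forms
$\dlog\bar c,\dlog\bar a_1,\dots,\dlog\bar a_{d-1}$ are a basis of
$\Omega^1_\kappa$. Hence the symbol is regular of level $m$.
\end{proof}

If $\kappa$ is separably closed, then $K^{ur}=K$. This completes the proof of
(\ref{int-henselian}). In arbitrary degree we obtain a bound which depends
neither on $p$ nor on the ramification of $K$.

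\begin{cor}
For $n\geq2$, every element of $H^n(K,\mu_p^{\otimes n})$ is a sum of at most
$\binom{d+2}{n}$ symbols.
\end{cor}

\begin{proof}
By (\ref{length}) and (\ref{filtration}, b), every element of $k_n(K)$ is
congruent modulo $U^1$ to a sum of at most
$\binom dn+\binom d{n-1}=\binom{d+1}n$ symbols. Let $t_1,\dots,t_d$ lift a
$p$-basis of $\kappa$, and put $t_{d+1}=\pi$. Consider the sums
$$\sum_s\{u_s,t_{s_1},\dots,t_{s_{n-1}}\},\qquad u_s\in1+\pi R,$$
where $s$ runs over the subsets of $\{1,\dots,d+1\}$ with $n-1$ elements. These
sums form a subgroup of $U^1$. By (\ref{filtration}, c), its intersection with
$U^m$ maps onto $\gr^m$ for every $m\geq1$. By (\ref{filtration}, e), it is all
of $U^1$. The total number of symbols is at most
$\binom{d+1}n+\binom{d+1}{n-1}=\binom{d+2}n$.
\end{proof}

\begin{thebibliography}{ABGV}

\bibitem[A]{A} A.~A. Albert, \emph{A note on normal division algebras of prime
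degree}, Bull. Amer. Math. Soc. \textbf{44} (1938), 649--652.

\bibitem[ABGV]{ABGV} A. Auel, E. Brussel, S. Garibaldi and U. Vishne,
\emph{Open problems on central simple algebras}, Transform. Groups \textbf{16}
(2011), 219--264.

\bibitem[BV]{BV} P. Belmans and M. Van den Bergh, \emph{Division algebras of
degree 5 are cyclic}, preprint (2026), arXiv:2612.05994.

\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology},
Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[CM]{CM} A. Chapman and K. McKinnie, \emph{Essential dimension, symbol
length and $p$-rank}, Canad. Math. Bull. \textbf{63} (2020), 882--890.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Cohomologie galoisienne des
corps valu\'es discrets hens\'eliens, d'apr\`es K. Kato et S. Bloch}, Algebraic
$K$-theory and its applications (Trieste, 1997), World Scientific, 1999,
120--163.

\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and
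Galois cohomology}, Cambridge Stud. Adv. Math. \textbf{101}, Cambridge
University Press, 2006.

\bibitem[J]{J} N. Jacobson, \emph{Abstract derivation and Lie algebras}, Trans.
Amer. Math. Soc. \textbf{42} (1937), 206--224.

\bibitem[K1]{K1} K. Kato, \emph{Galois cohomology of complete discrete
valuation fields}, Algebraic $K$-theory, Part II (Oberwolfach, 1980), Lecture
Notes in Math. \textbf{967}, Springer, 1982, 215--238.

\bibitem[K2]{K2} K. Kato, \emph{Symmetric bilinear forms, quadratic forms and
Milnor $K$-theory in characteristic two}, Invent. Math. \textbf{66} (1982),
493--510.

\bibitem[MS]{MS} A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk
SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[R]{R} M. Rost, \emph{A descent property for Pfister forms}, J.
Ramanujan Math. Soc. \textbf{14} (1999), 55--63.

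\end{thebibliography}

\end{document}
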